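\documentclass[a4paper, 12pt]{article}
\usepackage[a4paper, left=2.5cm, right=2.5cm, top=2.5cm, bottom=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
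\DeclareMathOperator{\dist}{dist}

\title{Optimal testing of Gaussian half-spaces in absolute and relative error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Deciding from few evaluations whether an unknown set is a half-space is a basic task of property testing. We study it for the Gaussian measure on $\R^n$. In the classical model, a tester has to reject every set whose symmetric difference with each half-space has measure larger than $\eps$. In the relative-error model, which is designed for rare events, this threshold is multiplied by the measure $p$ of the set. We prove that the optimal number of oracle calls is $\Theta(1/\eps)$ in both models. The constants depend neither on $n$ nor on $p$, and no information on $p$ is needed. In the classical model, this improves a bound of about $\eps^{-4}$. In the relative-error model with unknown $p$, it improves a bound which grows like $\eps^{-12}$ in the accuracy, like $\sqrt n$ in the dimension, and polylogarithmically in $1/p$. The tester first certifies the set in a layer next to its boundary and then uses points of this layer to examine all other depths.
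\end{abstract}

\section{Introduction}\label{sec:intro}
Half-spaces are the simplest model for an event which depends on many continuous parameters. Before such a model is fitted, one would like to know whether it is adequate. Learning a half-space in $\R^n$ takes a number of evaluations which is at least proportional to $n$. \emph{Testing}, that is, distinguishing half-spaces from sets which are far from every half-space, can be much cheaper. We refer to \cite{Goldreich17} for general background.

We consider Borel sets $A\subset\R^n$ and measure distances by the standard Gaussian measure of the symmetric difference. In the classical model, the tester asks whether points of its choice belong to $A$, and the tolerated distance is a number $\eps$. This says nothing about a rare event, since every set of measure $p\le\eps$ is close to the empty set. The \emph{relative-error} model of \cite{Chen25} therefore tolerates only the distance $\eps p$. In return, it provides the tester with random points of $A$.

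In the classical model, the authors of \cite{Matulef10} showed that a number of queries polynomial in $1/\eps$ suffices in every dimension. Their tester estimates the first-order Hermite weight and makes $O(\eps^{-12})$ queries, as recorded in \cite{Chen26b}. A tester based on noise stability, with about $\eps^{-4}$ queries, is described in \cite[Section 1.9]{Mossel15}. Other forms of access have been studied as well. With random labelled points, about $\sqrt n$ points are necessary and sufficient for fixed $\eps$ \cite{Balcan12,Harms19}. Settings in which the underlying distribution is unknown or cannot be trusted are treated in \cite{ChenPatel22,Chen26c}.

In the relative-error model, testing half-spaces on the discrete cube requires a number of calls which grows with $n$ \cite{Chen26a}. The Gaussian case is the subject of \cite{Chen26b}. If $p$ is known to high relative accuracy, the tester given there makes $O(\eps^{-14}\log^{13}(1/p))$ calls. If only a bound $p\ge p_{\min}$ is known, the number of calls is of order
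\[
\eps^{-2}\sqrt{n\log(1/p_{\min})}+\eps^{-12}\log^6(1/p_{\min}).
\]
The testers in \cite{Matulef10,Mossel15,Chen26b} estimate a quantity for which half-spaces are extremal and then apply a stability theorem. Each of these two steps costs powers of $1/\eps$. On the other side, the elementary lower bound has order $1/\eps$. To our knowledge, the true complexity has not been determined in either model.

We show that it is $\Theta(1/\eps)$ in both. Our tester does not estimate an extremal quantity. It measures the depth of a point by bisection along the difference of two samples. For a half-space, this difference reveals the thickness of the boundary layer which carries most of the mass. A first phase, of cost $o(1/\eps)$, verifies that the depth is an affine function on most of a window inside this layer. A second phase combines points of the window into test points at all relevant depths, at constant average cost per test point.

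Several ingredients go back to earlier work. The pattern of a linearity test followed by self-correction is due to \cite{Blum93}; versions over $\R^n$ are given in \cite{Fleming20,Arora23}. Spending fewer rounds on more expensive scales is Levin's work investment strategy; see \cite{Goldreich17}. We also need a dimension-free stable form of the Kac--Bernstein characterization of Gaussian laws. Results of this kind were recently obtained for testing bosonic quantum states \cite{Briet26,Yaghubi26}, and we include a short proof of the version that we use.

Section~\ref{sec:setting} contains the model, the algorithm and the main theorem, and verifies that half-spaces are accepted. In Section~\ref{sec:window}, we extract an affine function from a successful first phase. In Section~\ref{sec:error}, we bound the measure of the symmetric difference between the set and the resulting half-space, which yields the upper bounds. The lower bounds follow from two examples in Section~\ref{sec:lower}.

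\section{Problem Setting and Main Result}\label{sec:setting}
We begin with the two testing problems. Afterwards, we describe the algorithm which underlies both testers. The results are stated in Section~\ref{sec:main}.

\subsection{Half-spaces, oracles, and testers}
Let $\gamma$ be the standard Gaussian measure on $\R^n$ and let $\varphi_n$ be its density. A \emph{half-space} is a set $\{\ell\ge0\}$ or $\{\ell>0\}$, where $\ell:\R^n\to\R$ is affine, possibly constant. For a Borel set $A\subset\R^n$ we write
\[
p:=\gamma(A),\qquad \dist(A):=\inf\{\gamma(A\triangle H): H\text{ is a half-space}\}.
\]
If $p>0$, then $\mu:=\gamma(\,\cdot\mid A)$ denotes the conditional measure. The set $A$ is accessed through two kinds of \emph{calls}. A \emph{query} reveals whether a chosen point lies in $A$. A \emph{sample} is an independent random point with law $\mu$. Arithmetic with real numbers is exact, and a call may depend on the results of earlier calls.

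\begin{definition}[Testers]\label{def:tester}
Let $0<\eps\le1/2$. Consider a randomized algorithm which accepts with probability at least $2/3$ whenever its input $A$ is a half-space.
\begin{itemize}
\item[(I)] It is an absolute $\eps$-tester if it uses only queries and rejects with probability at least $2/3$ whenever $\dist(A)>\eps$.
\item[(II)] It is a relative $\eps$-tester if it uses queries and samples and rejects with probability at least $2/3$ whenever $\dist(A)>\eps p$. Here, only inputs with $p>0$ are considered.
\end{itemize}
In both cases, the algorithm receives no information on $p$.
\end{definition}

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. In the analysis of Algorithm~\ref{algo} below, we assume $\eps\le\eps_0$. The absolute constant $\eps_0>0$ is decreased finitely many times without further notice. We put $L:=\log(1/\eps)$.

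\subsection{Depth function and test procedure}
Fix a vector $v\in\R^n$. For $x\in\R^n$, we define $F_0(x):=1$ and
\begin{align*}
F_j(x):=\begin{cases}F_{j-1}(x)+2^{-j}, & \text{if } x-F_{j-1}(x)v\in A,\\ F_{j-1}(x)-2^{-j}, & \text{otherwise.}\end{cases}
\end{align*}
Evaluating $F_j(x)$ takes $j$ queries. We have $F_j\in(0,2)$ and $|F_j-F_k|<2^{-j}$ for $k\ge j$. The \emph{depth} is the function $F:=F_J$, where $J:=\lceil3\log_2(1/\eps)\rceil$.

\begin{example}\label{ex:halfspace}
Let $A$ be a half-space defined by an affine function $\ell$ with $\ell(x+v)=\ell(x)+1$. Induction on $j$ gives
\begin{align}\label{eq:clip}
\big|F_j(x)-\min\{2,\max\{0,\ell(x)\}\}\big|\le2^{-j}.
\end{align}
We call $v$ \emph{admissible} for $A$ if such an $\ell$ exists and its density under $\mu$ is at least $c_0$ on $(0,2)$. Here, $c_0>0$ is the absolute constant of Lemma~\ref{lem:direction}.
\end{example}

For an arbitrary set $A$ with $p>0$, the algorithm uses three auxiliary distributions. Let
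\[
I_-:=[\tfrac{14}{16},\tfrac{15}{16}],\qquad I_+:=[\tfrac{17}{16},\tfrac{18}{16}],\qquad A_\pm:=\{x\in A:F(x)\in I_\pm\},\qquad \mu_\pm:=\gamma(\,\cdot\mid A_\pm).
\]
A point $x\in A$ lies in $A_\pm$ exactly if $F_5(x)=1\pm3/32$, and then $F_j(x)\in I_\pm$ for all $j\ge5$. Hence, we can draw from $\mu_\pm$ by rejection sampling, with one sample and five queries per attempt. Next, let
\[
W(x):=1_A(x)\,\eps^{(F(x)-1)^2},\qquad Z:=\int W\dd\gamma\le p,\qquad \mathrm{d}\nu:=Z^{-1}W\dd\gamma .
\]
We draw from $\nu$ by keeping a sample $x$ with probability $W(x)$.

We also need two families of coefficients. Let $\cO_m$ be the group of orthogonal $m\times m$ matrices which fix $\one=(1,\dots,1)^T$, and let $O_*:=\frac12\one\one^T-\mathrm{Id}_4\in\cO_4$. For a power of two $R\ge64$, put $m:=4R^2$ and $\sigma_i:=(-1)^i$, and define
\[
a_i(\theta):=\frac1m+\sigma_i\frac{\sqrt{2(m-1)}}{m}\cdot\begin{cases}\cos\theta,& 1\le i\le m/2,\\ \sin\theta,& m/2<i\le m.\end{cases}
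\]
For every $\theta$, these numbers satisfy
\begin{align}\label{eq:coeff}
\sum_i a_i=\sum_i a_i^2=1,\qquad \max_i|a_i|\le 1/R,\qquad \sum_i|a_i|\le2R.
\end{align}

\begin{algo}\label{algo}
The input consists of the oracles for $A$, the vector $v$ and the accuracy $\eps$. All random choices are independent. The algorithm accepts if none of the following steps rejects.
\begin{description}
\item[Step 0.] Draw $N_0:=\lceil100/c_0\rceil$ samples. Reject unless both $A_-$ and $A_+$ are hit.
\item[Step 1.] Perform $\lceil\eps^{-1/2}\rceil$ rounds. In each round, draw $X_1,\dots,X_4\sim\nu$. With probability $1/2$ take $O=O_*$, and otherwise draw $O$ from the Haar measure on $\cO_4$. Put $Y_i:=\sum_jO_{ij}X_j$. Reject unless
\begin{align}\label{eq:step1}
Y_i\in A\quad\text{and}\quad\Big|F(Y_i)-\sum_jO_{ij}F(X_j)\Big|\le3\eps^3\qquad\text{for }i=1,\dots,4.
\end{align}
\item[Step 2.] For each power of two $R$ with $64\le R\le L^2$, perform $\lceil1/(\eps R^3)\rceil$ rounds. In each round, draw $X_i\sim\mu_{\sigma_i}$ for $i=1,\dots,4R^2$, draw $\theta$ uniformly from $[0,2\pi)$, and query $Y:=\sum_ia_i(\theta)X_i$. For $j=5,6,\dots,J$, compute
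\[
s_j:=\sum_ia_i(\theta)F_j(X_i),
\]
and stop at the first $j$ with $|s_j|>2R\,2^{-j}$. For this $j$, reject if $s_j>0$ and $Y\notin A$, or if $s_j<0$ and $Y\in A$. If there is no such $j$, the round is passed.
\item[Step 3.] Perform $\lceil1/\eps\rceil$ rounds. In each round, draw $X\sim\mu$ and $X_1,X_2,X_3\sim\mu_+$. Reject if $Y:=(X+X_1+X_2-X_3)/2\notin A$.
\end{description}
\end{algo}

\subsection{Complexity of testing half-spaces}\label{sec:main}
Proposition~\ref{prop:core} describes Algorithm~\ref{algo} for a fixed vector $v$. Its second part holds for every $v$, so a poor choice of $v$ cannot lead to the acceptance of a distant set. Theorem~\ref{thm:main} determines the complexity of both problems in Definition~\ref{def:tester}.

\begin{proposition}\label{prop:core}
There are absolute constants $\eps_0,\widehat C>0$ such that the following holds for all $n\ge1$, all $0<\eps\le\eps_0$, all $v\in\R^n$ and all Borel sets $A\subset\R^n$ with $p>0$.
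\begin{itemize}
\item[(i)] If $A$ is a half-space and $v$ is admissible, then Algorithm~\ref{algo} accepts with probability at least $0.98$, and its expected number of calls is at most $\widehat C/\eps$.
\item[(ii)] If Algorithm~\ref{algo} accepts with probability at least $1/20$, then $\dist(A)\le\widehat C\eps p$.
\end{itemize}
\end{proposition}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n\ge1$ and $0<\eps\le1/2$ there exist an absolute $\eps$-tester and a relative $\eps$-tester which always make at most $C/\eps$ calls. Conversely, for $\eps\le1/16$, every tester of either kind makes at least $1/(48\eps)$ calls in the worst case.
\end{theorem}

The upper bounds are proved in five steps.
\begin{itemize}
\item[(P1)] A half-space passes Algorithm~\ref{algo} at expected cost $O(1/\eps)$, and two samples are likely to provide an admissible vector.
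\item[(P2)] If Steps 0 and 1 are likely to be passed, there is an affine function $\ell$ such that $A_\pm$ nearly coincides with the slab $\{\ell\in I_\pm\}$, and $|F-\ell|\le\eps^2$ on most of this slab. The exceptional fraction is at most $\eps^{1/6}$.
\item[(P3)] Step 2 improves the accuracy from $\eps^{1/6}$ to $\eps$. For $H:=\{\ell\ge0\}$, we obtain
\[\gamma(H\setminus A)\le C\eps p.\]
\item[(P4)] Step 3 excludes parts of $A$ which lie far outside $H$. This gives
\[\gamma(A\setminus H)\le C\eps p.\]
\item[(P5)] Both testing problems reduce to Proposition~\ref{prop:core}, applied to $A$ or to its complement.
\end{itemize}

\begin{remark}
Algorithm~\ref{algo}, with $v$ chosen as a difference of two samples, queries only affine combinations of samples. It therefore commutes with invertible affine maps. Consequently, the relative tester for sets with $p\le3/4$, which we construct in Section~\ref{sec:reduction}, works without change for every non-degenerate Gaussian measure, even if its mean and covariance are unknown.
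\end{remark}

\subsection{Acceptance of half-spaces}
We now prove (P1). The first lemma expresses that all half-spaces with $p\le3/4$ have comparable boundary layers after rescaling.

\begin{lemma}\label{lem:direction}
There is an absolute constant $c_0>0$ with the following property. If $A$ is a half-space with $0<p\le3/4$ and $X,X'$ are samples, then one of the vectors $\pm(X-X')$ is admissible with probability at least $0.99$.
\end{lemma}
\begin{proof}
Up to its boundary, $A=\{\langle w,x\rangle\ge t\}$ with $\|w\|_2=1$ and $t\ge-1$. Put $t_1:=\max\{1,t\}$ and $h(x):=t_1(\langle w,x\rangle-t)$. The density of $h$ under $\mu$ is proportional to $\exp(-ty/t_1-y^2/(2t_1^2))$ for $y>0$. This function lies between $e^{-y-y^2/2}$ and $e^{2-y}$. Hence, the density lies between $ce^{-y-y^2/2}$ and $Ce^{-y}$. The upper bound shows that $b:=|h(X)-h(X')|$ lies in a fixed compact subinterval of $(0,\infty)$ with probability at least $0.99$. On this event, take $\ell:=h/b$ and choose the sign such that $\ell(x+v)=\ell(x)+1$. The lower bound on the density of $h$ gives the claim.
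\end{proof}

The random angle in Step 2 spreads the depth of the test point evenly over a long interval.

\begin{lemma}\label{lem:arcsine}
Let $R\ge64$ be a power of two, let $u_i\in I_{\sigma_i}$ be fixed, and let $\theta$ be uniform on $[0,2\pi)$. On $[-R/16,R/16]$, the density of $\sum_ia_i(\theta)u_i$ lies between $1/R$ and $5/R$.
\end{lemma}
\begin{proof}
The difference of a point of $I_+$ and a point of $I_-$ lies in $[1/8,1/4]$, and each half of the index set contains $m/4$ such pairs. Thus, the sum equals $\bar u+r\cos(\theta-\theta_0)$, where $0\le\bar u\le9/8$ and $\sqrt{m-1}/16\le r\le\sqrt{m-1}/8$. In particular, $R/9\le r\le R/4$. For $|u|\le R/16$ we have $|u-\bar u|\le3r/4$. The density at $u$ is $\pi^{-1}(r^2-(u-\bar u)^2)^{-1/2}$, and both bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}~(i)]
Let $\ell$ be as in Example~\ref{ex:halfspace}. By~\eqref{eq:clip}, we have $\mu(A_\pm)\ge c_0/16$. Hence, Step 0 rejects with probability at most $2e^{-100/16}<0.01$, and a draw from $\mu_\pm$ takes $O(1)$ calls in expectation.

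We turn to Step 1. Since $W\ge e^{-2}$ on $\{|\ell-1|\le L^{-1/2}\}$, we have $Z/p\ge cL^{-1/2}$. The expected cost of the step is therefore $O(\eps^{-1/2}L^{3/2})$. Since $\ell$ is affine and $O\in\cO_4$,
\[
\sum_i(\ell(Y_i)-1)^2=\sum_i(\ell(X_i)-1)^2 .
\]
If this sum is less than one, all eight values of $\ell$ lie in $(0,2)$. Then~\eqref{eq:step1} follows from~\eqref{eq:clip} and $\sum_j|O_{ij}|\le2$. Otherwise,~\eqref{eq:clip} gives $\sum_i(F(X_i)-1)^2\ge1-8\eps^3$, so that $\prod_iW(X_i)\le2\eps$. This has probability at most $2\eps(p/Z)^4\le C\eps L^2$. In total, Step 1 rejects with probability at most $C\eps^{1/2}L^2\le0.01$.

Step 2 never rejects, because $|s_j-\ell(Y)|\le2R\,2^{-j}$ by~\eqref{eq:clip} and~\eqref{eq:coeff}. To bound its cost, we condition on the $X_i$ and apply Lemma~\ref{lem:arcsine} with $u_i=F_j(X_i)$. The loop continues beyond level $j$ with probability at most $20\cdot2^{-j}$, and each level takes $4R^2$ queries. Thus, a round has expected cost $O(R^2)$. The whole step has expected cost at most
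\[
C\sum_RR^2\Big(1+\frac1{\eps R^3}\Big)\le CL^4+\frac C\eps\le\frac C\eps .
\]

In Step 3, we have $\ell(X)\ge0$ and $\ell(X_1)+\ell(X_2)-\ell(X_3)\ge1$. Hence, this step never rejects. Its expected cost is $O(1/\eps)$.
\end{proof}

\section{Affine approximation of the depth}\label{sec:window}
We come to (P2). From now on, $A$ is an arbitrary set which is not rejected too often.

\begin{assumption}[Acceptance]\label{ass}
The set $A$ is Borel with $p>0$, the vector $v$ is fixed, $\eps\le\eps_0$, and Algorithm~\ref{algo} accepts with probability at least $1/20$.
\end{assumption}

We record two consequences. Step 0 implies $\mu(A_\pm)\ge1/(20N_0)$. Moreover, a round which is repeated $N$ times rejects with probability at most $\log(20)/N\le3/N$.

\begin{theorem}\label{thm:window}
Let Assumption~\ref{ass} hold and put $\tau:=\eps^{1/6}$. Then there is a non-constant affine function $\ell$ with the following properties.
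\begin{itemize}
\item[(i)] The density of $\ell$ under $\gamma$ equals $p\lambda$, where
\begin{align}\label{eq:lambda}
\lambda(u)=\lambda(0)e^{-\alpha u-\beta u^2},\qquad |\log\lambda(0)|\le C,\quad|\alpha|\le C,\quad0<\beta\le C.
\end{align}
\item[(ii)] Let $\gamma_\pm:=\gamma(\,\cdot\mid\ell\in I_\pm)$. There are Borel sets $\cG_\pm$ on which $|F-\ell|\le\eps^2$, such that for all Borel sets $B$
\begin{align}\label{eq:dominate}
\gamma_\pm(\cG_\pm)\ge1-\tau,\qquad\mu_\pm(B)\ge(1-\tau)\,\gamma_\pm(B\cap\cG_\pm).
\end{align}
\end{itemize}
\end{theorem}

Here and in Section~\ref{sec:error}, we use the following standard estimates. Let $\xi,\xi'$ be jointly Gaussian standard vectors with $\E[\xi\xi'^T]=\rho\,\mathrm{Id}$. If $q_1,q_2\ge1$ and $(q_1-1)(q_2-1)\ge\rho^2$, then hypercontractivity \cite[Chapters 9--11]{ODonnell14} gives
\begin{align}\label{eq:hyper}
\Prob[\xi\in B,\ \xi'\in B']\le\Prob[\xi\in B]^{1/q_1}\,\Prob[\xi'\in B']^{1/q_2}
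\end{align}
for all Borel sets $B,B'$. Next, let $\Gamma$ be a non-degenerate Gaussian measure and let $P\ne0$ be a polynomial of degree at most two. For integers $k\ge1$ and for $s>0$,
\begin{align}\label{eq:poly}
\|P\|_{L^k(\Gamma)}\le k\|P\|_{L^2(\Gamma)},\qquad\Gamma\big(|P|\le s\|P\|_{L^2(\Gamma)}\big)\le C\sqrt s .
\end{align}
The first bound is again a form of hypercontractivity. The second is the Carbery--Wright inequality \cite{Carbery01}.

\subsection{Almost invariant densities}
The group $\cO_m$ acts on $(\R^n)^m$ by mixing the $m$ components. This induces orthogonal operators $U_O\Psi(x):=\Psi(O^{-1}x)$ on the real Hilbert space $L^2(\R^n)^{\otimes m}$. Let $\Pi$ be the Haar average of $U_O$ over $\cO_4$, which is the orthogonal projection onto the invariant functions. For a unit vector $\psi\in L^2(\R^n)$, put
\[
D(\psi):=\|\psi^{\otimes4}-\Pi\psi^{\otimes4}\|^2=1-\langle\psi^{\otimes4},\Pi\psi^{\otimes4}\rangle .
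\]

\begin{lemma}\label{lem:bernstein}
Let $f$ be a probability density on $\R^n$ with $D(\sqrt f)\le1/32$. Then there is a non-degenerate Gaussian density $g$ with $\|\sqrt f-\sqrt g\|^2\le4D(\sqrt f)$.
\end{lemma}

This is a variant, for real wave functions, of the soundness of the Gaussianity tests in \cite{Briet26,Yaghubi26}, and we claim no novelty for the statement. The first part of the proof is modelled on the computation of the spectral gap of Kac's walk in \cite{Carlen03}. The last part is \L{}ojasiewicz's argument for the length of a gradient trajectory.

\begin{proof}
1. Let $\psi$ be any unit vector, $D:=D(\psi)$ and $\Psi:=\psi^{\otimes5}$. Let $\Pi_0$ be the average of $U_O$ over $\cO_5$. For $j=1,\dots,5$, let $\Pi_j$ be the average over the stabilizer of the basis vector $e_j$. Thus, $\Pi_j$ acts as $\Pi$ on the four factors other than the $j$-th. Put $\omega:=\Psi-\Pi_0\Psi$ and $\omega_j:=\Pi_j\omega$. By permutation symmetry, $a:=\|\omega_j\|^2$ and $b:=\langle\omega_i,\omega_j\rangle$ do not depend on $i\ne j$. We have
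\[
\omega-\omega_j=\Psi-\Pi_j\Psi,\qquad\langle\omega,\omega_j\rangle=a,\qquad\|\omega\|^2=a+D.
\]

The group $\cO_5$ is the orthogonal group of the four-dimensional space $\one^\perp$, whose unit sphere we denote by $S^3$. The stabilizer of $e_j$ is that of the unit vector $z_j$ in the direction $e_j-\one/5$, and $\langle z_i,z_j\rangle=-1/4$ for $i\ne j$. Hence, $\Omega(Oz_1):=U_O\omega_1$ defines a continuous equivariant map on $S^3$. It has mean zero and satisfies $\Omega(z_j)=\omega_j$. The kernel $\langle\Omega(z),\Omega(z')\rangle$ is a continuous positive definite function of the angle $\vartheta$ between $z$ and $z'$. By Schoenberg's theorem \cite{Schoenberg42}, every such function on $S^3$ has the form
\[
\sum_{k\ge0}\kappa_k\frac{\sin((k+1)\vartheta)}{(k+1)\sin\vartheta},\qquad\kappa_k\ge0,\quad \sum_k\kappa_k<\infty .
\]
Here, $\sum_k\kappa_k=a$, and $\kappa_0=0$ because the mean vanishes. At $\cos\vartheta=-1/4$, the fraction equals $-1/4$, $-1/4$ and $7/32$ for $k=1,2,3$. For $k\ge4$, it is at most $4/(5\sqrt{15})<7/32$. We conclude that $b\le7a/32$.

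The Cauchy--Schwarz inequality for $\omega$ and $\sum_j\omega_j$ gives $25a^2\le(a+D)(5a+20b)$. Rearranging, we get $20a(a-b)\le D(5a+20b)\le75aD/8$. Hence, $a-b\le15D/32$, which also holds if $a=0$. It follows that
\begin{align}\label{eq:overlap}
\langle\Psi-\Pi_1\Psi,\Psi-\Pi_2\Psi\rangle=D-(a-b)\ge\tfrac{17}{32}D .
\end{align}

2. The tensor $\chi:=\psi^{\otimes4}-\Pi\psi^{\otimes4}$ is symmetric. Split each factor into $\R\psi\oplus\psi^\perp$, and let $w_k$ be the squared norm of the part of $\chi$ with exactly $k$ factors in $\psi^\perp$. Then $\sum_kw_k=D$ and $w_0=D^2$. The left-hand side of~\eqref{eq:overlap} is the squared norm of the part of $\chi$ whose first factor lies in $\R\psi$. Therefore,
\[
\tfrac{17}{32}D\le\sum_{k=0}^4\Big(1-\frac k4\Big)w_k\le\frac D2+\frac{D^2}2+\frac{w_1}4 .
\]
If $D\le1/32$, this yields $w_1\ge D/16$. The derivative of $D$ in a direction $h\perp\psi$ equals $8\langle\chi,h\otimes\psi^{\otimes3}\rangle$. Thus, the gradient of $D$ on the unit sphere satisfies
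\begin{align}\label{eq:PL}
\|\nabla D(\psi)\|^2=16w_1\ge D(\psi)\qquad\text{whenever }D(\psi)\le1/32 .
\end{align}

3. Since $D$ is a continuous polynomial on a Hilbert space, the flow $\dot\psi_t=-\nabla D(\psi_t)$ on the unit sphere, started at $\sqrt f$, exists for all $t\ge0$. Along the flow, $D$ does not increase. As long as $D>0$, inequality~\eqref{eq:PL} gives
\[
\frac{\mathrm d}{\mathrm dt}D\le-D,\qquad\|\dot\psi_t\|\le\frac{\|\nabla D\|^2}{\sqrt D}=-2\frac{\mathrm d}{\mathrm dt}\sqrt D .
\]
If $D$ reaches zero, the flow is stationary. In either case, it converges to a unit vector $\phi$ with $D(\phi)=0$ and $\|\phi-\sqrt f\|^2\le4D(\sqrt f)$. The same bound holds for $|\phi|$.

Put $g:=\phi^2$ and let $X_1,\dots,X_4$ be independent with density $g$. Their joint law is invariant under $O_*$. Hence, the linear forms given by the first two rows of $O_*$ are independent. The Darmois--Skitovich theorem \cite[Chapter 3]{Kagan73} states that independent real random variables are normal if two linear forms in them, with all coefficients non-zero, are independent. Applied to $\langle w,X_i\rangle$ for each $w\in\R^n$, it shows that $X_1$ is Gaussian. Its law is non-degenerate since it has a density.
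\end{proof}

\subsection{Almost affine functions}
Let $\Gamma$ be a non-degenerate Gaussian measure and let $X_1,\dots,X_4\sim\Gamma$ be independent. The point $Y:=(-X_1+X_2+X_3+X_4)/2$ has law $\Gamma$ as well. For a Borel function $h:\R^n\to\R$, put
\[
\Delta h:=h(Y)-\tfrac12\big(-h(X_1)+h(X_2)+h(X_3)+h(X_4)\big).
\]
This vanishes for affine $h$. In the following converse, it is important that the precision $\eta$ may be far smaller than the failure probability $\delta$.

\begin{lemma}\label{lem:linear}
There is an absolute constant $\delta_0>0$ such that the following holds. If $\eta>0$, $0<\delta\le\delta_0$ and $\Prob[|\Delta h|>\eta]\le\delta$, then there is an affine function $\ell$ with
\[
\Gamma\big(|h-\ell|>C\eta\delta^{-1/2}\big)\le3\delta .
\]
\end{lemma}
\begin{proof}
After an affine change of variables, we may assume $\Gamma=\gamma$. For affine $\ell$, write $T_\ell(M):=\gamma(|h-\ell|>M)$. Let $\tau_0:=72^{-3}$.

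1. Let $M\ge\eta$. If $|\Delta h|\le\eta$ and $|h-\ell|\le M$ at all four points $X_i$, then $|h-\ell|\le3M$ at $Y$. The correlation of $Y$ and $X_i$ is $\pm1/2$. Hence,~\eqref{eq:hyper} with $q_1=q_2=3/2$ gives $T_\ell(3M)\le\delta+4T_\ell(M)^{4/3}$. If $T_\ell(M)\le\tau_0$, the right-hand side is at most $\delta+T_\ell(M)/18$. Since $T_\ell$ is non-increasing, we can iterate and obtain
\begin{align}\label{eq:tail}
T_\ell(3^kM)\le2\delta+18^{-k}\qquad\text{for all }k\ge0 .
\end{align}

2. Let $h_1\in L^2(\gamma)$. The map $h_1\mapsto\E[\Delta h_1\mid Y=\cdot\,]$ multiplies the Hermite component of degree $d$ by $1-\frac32\,2^{-d}+\frac12(-2)^{-d}$. For $d\ge2$, this factor is at least $3/4$. Hence, the affine part $\ell_1$ of $h_1$ satisfies $\|h_1-\ell_1\|_{L^2(\gamma)}^2\le2\,\E[(\Delta h_1)^2]$.

3. Suppose that $M\ge\eta$ and $T_\ell(M)\le\tau_0$. Let $h_1$ be equal to $h-\ell$ where $|h-\ell|\le3^kM$, and zero elsewhere. We always have $|\Delta h_1|\le3^{k+1}M$. By~\eqref{eq:tail}, we have $|\Delta h_1|\le\eta$ outside an event of probability $11(\delta+18^{-k})$. Part 2 and Chebyshev's inequality yield
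\[
T_{\ell+\ell_1}(M/2)\le2\delta+18^{-k}+8\eta^2/M^2+792\,(9^k\delta+2^{-k}).
\]
We fix first a large $k$, then a small $\delta_0$ and a large $C_1\ge1$, such that this is at most $\tau_0$ for all $M\ge C_1\eta$.

Now start with $\ell=0$ and an $M\ge C_1\eta$ so large that $T_0(M)\le\tau_0$. After finitely many halvings of $M$, we obtain an affine $\ell$ with $T_\ell(C_1\eta)\le\tau_0$. It remains to apply~\eqref{eq:tail} with the least $k$ such that $18^{-k}\le\delta$, for which $3^k\le3\delta^{-1/2}$.
\end{proof}

\subsection{Identification of the window}
We combine the two lemmas. The first shows that $\nu$ is nearly Gaussian, and the second identifies this Gaussian.

\begin{proof}[Proof of Theorem~\ref{thm:window}]
1. Put $\delta:=\eps^{1/4}$ and let $f:=W\varphi_n/Z$ be the density of $\nu$. Consider a round of Step 1 with a Haar distributed matrix $O$. Since $\varphi_n^{\otimes4}$ is invariant under $\cO_4$,
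\[
1-D(\sqrt f)=\E\prod_{i=1}^4\Big(\frac{W(Y_i)}{W(X_i)}\Big)^{1/2}.
\]
If~\eqref{eq:step1} holds, then $\sum_i(F(Y_i)-1)^2\le\sum_i(F(X_i)-1)^2+C\eps^3$, and the product is at least $1-CL\eps^3$. For each of the two ways of choosing $O$, condition~\eqref{eq:step1} fails with probability at most $6\eps^{1/2}$. Thus, $D(\sqrt f)\le C\eps^{1/2}$. Lemma~\ref{lem:bernstein} provides a Gaussian measure $\Gamma$ with density $g$ such that
\begin{align}\label{eq:TV}
\int|f-g|\dd x\le2\|\sqrt f-\sqrt g\|\le C\delta .
\end{align}

By~\eqref{eq:TV}, condition~\eqref{eq:step1} for $O=O_*$ fails with probability at most $C\delta$ if the $X_i$ are drawn from $\Gamma$. Its first row states that $|\Delta F|\le3\eps^3$. By Lemma~\ref{lem:linear} and $\Gamma(\R^n\setminus A)\le C\delta$, there is an affine $\ell$ such that
\begin{align}\label{eq:good}
\cG:=\{x\in A:|F(x)-\ell(x)|\le\eps^2\}\quad\text{satisfies}\quad\Gamma(\R^n\setminus\cG)\le C\delta .
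\end{align}

2. Define $g_*:=\eps^{(\ell-1)^2}\varphi_n/Z$. Then $P:=\log(g_*/g)$ is a polynomial of degree at most two. On $\cG$, we have $|\log(g_*/f)|\le3L\eps^2\le\delta$. By~\eqref{eq:TV} and Markov's inequality, $|f/g-1|\le C\delta$ outside a set of $\Gamma$-measure $1/4$. Hence, $|P|\le C\delta$ on a set of $\Gamma$-measure at least $1/2$. The second bound in~\eqref{eq:poly} now gives $\|P\|_{L^2(\Gamma)}\le C\delta$, and the first one gives
\[
\int|g_*-g|\dd x=\int|e^P-1|\dd\Gamma\le\sum_{k\ge1}\frac{(Ck\delta)^k}{k!}\le C\delta .
\]
Together with~\eqref{eq:TV} and~\eqref{eq:good}, this shows that both $f$ and $g_*$ have integral at most $C\delta$ over $\R^n\setminus\cG$. For $u\in I:=[3/4,5/4]$, we have $\eps^{(u-1)^2}\ge\eps^{1/16}$. Since $Z\le p$, we conclude that
\begin{align}\label{eq:flat}
\gamma\big((\{\ell\in I\}\cup A_-\cup A_+)\setminus\cG\big)\le C\eps^{3/16}p .
\end{align}

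3. We prove (i). By Step 0 and~\eqref{eq:flat}, the sets $A_\pm\cap\cG$ have measure at least $cp$. On these sets, $\ell$ is within $\eps^2$ of $I_\pm$. Hence, $\ell$ is not constant, and $\lambda$ has the form in~\eqref{eq:lambda} with $\beta>0$. Moreover, $\lambda\ge c$ at some point within $\eps^2$ of $I_-$, and at some point within $\eps^2$ of $I_+$. By log-concavity, $\lambda\ge c$ on $I_0:=[31/32,33/32]$.

On the other hand,~\eqref{eq:flat} and $\cG\subset A$ imply $\int_I\lambda\le2$. For $u,u'\in I_0$ we have $\lambda((u+u')/2)\ge\sqrt{c\lambda(u)}$, and integration over $u'$ gives $\lambda(u)\le C$. Thus, the quadratic polynomial $\log\lambda$ is bounded on $I_0$ by an absolute constant. The same then holds for its coefficients.

4. We prove (ii). Put $S_\pm:=\{\ell\in I_\pm\}$ and $\cG_\pm:=A_\pm\cap S_\pm\cap\cG$. At a point of $(A_\pm\triangle S_\pm)\cap\cG$, the value of $\ell$ is within $\eps^2$ of an endpoint of $I_\pm$. By (i), such points have measure at most $C\eps^2p$, whereas $\gamma(S_\pm)\ge cp$. With~\eqref{eq:flat} and $3/16>1/6$, we obtain
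\[
\gamma\big((A_\pm\cup S_\pm)\setminus\cG_\pm\big)\le\tau\gamma(S_\pm).
\]
This gives $\gamma_\pm(\cG_\pm)\ge1-\tau$ and $\gamma(A_\pm)\le(1+\tau)\gamma(S_\pm)$, which implies~\eqref{eq:dominate}.
\end{proof}

\section{Error Analysis with Hypercontractivity}\label{sec:error}
It remains to prove (P3)--(P5). Let $\ell$ and $\lambda$ be as in Theorem~\ref{thm:window}, and put $H:=\{\ell\ge0\}$. We write points as $x=(u,\xi)$, where $u=\ell(x)$ and $\xi\in\R^{n-1}$ is the component of $x$ orthogonal to $\nabla\ell$. Under $\gamma$ and under $\gamma_\pm$, the vector $\xi$ is standard Gaussian and independent of $u$. For $n=1$ it is absent, and~\eqref{eq:hyper} holds trivially. The error at depth $u$ is
\[
\cE(u):=\Prob[(u,\xi)\in A\triangle H]\in[0,1].
\]
With this notation,
\begin{align}\label{eq:slices}
\frac{\gamma(H\setminus A)}{p}=\int_0^\infty\lambda\cE\dd u,\qquad\frac{\gamma(A\setminus H)}{p}=\int_{-\infty}^0\lambda\cE\dd u .
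\end{align}

\subsection{Layers of moderate depth}
A fraction $\tau$ of the window is unreliable, and $\tau$ is much larger than the error that we have to detect. However, each point of the window has only a small correlation with the test point of Step 2. For this reason, the unreliable points cannot hide a set of errors.

\begin{lemma}\label{lem:layers}
Let Assumption~\ref{ass} hold. Then $\int_{-s}^s\cE\dd u\le C\eps s^4$ for $1\le s\le L^2/32$.
\end{lemma}
\begin{proof}
Fix a scale $R$ of Step 2, so that $m=4R^2\le4L^4$. Put
\[
B:=(A\triangle H)\cap\{\eps\le|\ell|\le R/16\},\qquad\zeta:=\frac1R\int_{\eps\le|u|\le R/16}\cE\dd u .
\]
We claim that $\zeta\le6\eps R^3$. For the proof, we may assume $\zeta\ge\eps$.

1. A round rejects if $Y\in B$ and $X_i\in\cG_{\sigma_i}$ for all $i$. Indeed, in this case $|s_J-\ell(Y)|\le2R\eps^2\le\eps/2$. Thus, $s_J$ has the sign of $\ell(Y)$ and $|s_J|\ge\eps/2>2R\,2^{-J}$, so the loop stops at some $j\le J$. Since $|s_j-s_J|\le2R\,2^{-j}<|s_j|$, the number $s_j$ has this sign as well. As $Y\in A\triangle H$, the round rejects.

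2. Let $\Prob^*$ refer to the ideal round in which $X_i=(u_i,\xi_i)$ has law $\gamma_{\sigma_i}$. By~\eqref{eq:dominate}, an actual round rejects with probability at least
\begin{align}\label{eq:ideal}
(1-\tau)^m\,\Prob^*[Y\in B\text{ and }X_i\in\cG_{\sigma_i}\text{ for all }i].
\end{align}
By Markov's inequality, the vector $\mathbf u=(u_1,\dots,u_m)$ satisfies, with probability at least $1-m\sqrt\tau$,
\[
\Prob^*[X_i\notin\cG_{\sigma_i}\mid\mathbf u]\le\sqrt\tau\qquad\text{for all }i.
\]
Fix such a vector and put $\zeta_{\mathbf u}:=\Prob^*[Y\in B\mid\mathbf u]$. We have $Y=(\sum_ia_iu_i,\sum_ia_i\xi_i)$. Given $\mathbf u$ and $\theta$, the second component is standard Gaussian by~\eqref{eq:coeff}. Hence, Lemma~\ref{lem:arcsine} gives $\zeta_{\mathbf u}\ge\zeta\ge\eps$.

3. Given $\mathbf u$ and $\theta$, the correlation between $\xi_i$ and the second component of $Y$ is $a_i$, and $|a_i|\le1/R$. We apply~\eqref{eq:hyper} with $q_1=q_2=1+1/R$ and average over $\theta$ by Jensen's inequality. This gives
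\[
\Prob^*[Y\in B,\ X_i\notin\cG_{\sigma_i}\mid\mathbf u]\le\zeta_{\mathbf u}^{R/(R+1)}\tau^{1/4}\le\zeta_{\mathbf u}\,\eps^{1/24-1/65}\le\zeta_{\mathbf u}\,\eps^{1/40}.
\]
By a union bound over $i$, the quantity~\eqref{eq:ideal} is at least
\[
(1-\tau)^m(1-m\sqrt\tau)(1-m\eps^{1/40})\,\zeta\ge\zeta/2 .
\]
By Assumption~\ref{ass}, it is at most $3\eps R^3$. This proves the claim.

Adding the interval $|u|<\eps$, we obtain $\int_{-R/16}^{R/16}\cE\dd u\le7\eps R^4$. The lemma follows by taking the smallest power of two $R\ge\max\{64,16s\}$.
\end{proof}

To use this estimate in~\eqref{eq:slices}, we need $\lambda$ to decay. The algorithm does not have to test this. If $\lambda$ decayed slowly, then $A$ would have measure larger than $p$. The next lemma proves (P3).

\begin{lemma}\label{lem:inside}
Let Assumption~\ref{ass} hold. There is an absolute constant $K_0\ge2$ such that
\begin{align}\label{eq:decay}
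\alpha+\beta u\ge1/K_0\qquad\text{for all }u\ge K_0 .
\end{align}
Moreover, $\gamma(H\setminus A)\le C\eps p$.
\end{lemma}
\begin{proof}
By~\eqref{eq:lambda}, we have $\lambda(0)\ge c_1$ for an absolute constant $c_1\in(0,1]$. Put $K_0:=1+3/c_1$. Lemma~\ref{lem:layers} gives $\int_0^{K_0}\cE\dd u\le1$. Suppose that $\alpha K_0+\beta K_0^2<1$. Then $\lambda\ge c_1/e$ on $[0,K_0]$ by log-concavity, and
\[
1\ge\frac{\gamma(A\cap H)}p\ge\int_0^{K_0}\lambda(1-\cE)\dd u\ge\frac{c_1}e(K_0-1)=\frac3e .
\]
This contradiction proves~\eqref{eq:decay}. Consequently, $\lambda(u)\le Ce^{-u/K_0}$ for all $u\ge0$. We split the first integral in~\eqref{eq:slices} into unit intervals and use Lemma~\ref{lem:layers} as far as it applies. This yields
\[
\int_0^\infty\lambda\cE\dd u\le C\eps\sum_{k\ge1}k^4e^{-k/K_0}+Ce^{-L^2/(32K_0)}\le C\eps .\qedhere
\]
\end{proof}

\subsection{Points far outside the half-space}
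For $u<0$, the weight $\lambda(u)$ can be very large when $p$ is small. A part of $A$ may therefore carry much of $\mu$ while filling a negligible fraction of its layers. Step 3 detects such a part. It moves a sample halfway towards the window, and the result is unlikely to lie in $A$. This is (P4).

\begin{lemma}\label{lem:outside}
Let Assumption~\ref{ass} hold. Then $\gamma(A\setminus H)\le C\eps p$.
\end{lemma}
\begin{proof}
For $K\ge0$, put $M_K:=\mu(\ell<-K)=\int_{-\infty}^{-K}\lambda\cE\dd u$. We have to show that $M_0\le C\eps$. Let $K\ge K_0$, and let $\Prob^*$ refer to the ideal round of Step 3 in which $X\sim\mu$ and $X_1,X_2,X_3\sim\gamma_+$.

1. The variable $z:=\ell(X_1)+\ell(X_2)-\ell(X_3)$ takes values in $[1,19/16]$. By~\eqref{eq:lambda}, its density is at most $C$. If $\ell(X)=u<-K$, then $u':=\ell(Y)=(u+z)/2$ is negative. At negative depths, $\cE$ is the measure of the slice of $A$. We write $\mathrm d\mu=p^{-1}1_A\dd\gamma$ and apply~\eqref{eq:hyper} to the second components of $X$ and $Y$, with $\rho=1/2$, $q_1=5/4$ and $q_2=2$. This gives
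\begin{align}\label{eq:far}
\Prob^*[\ell(X)<-K,\ Y\in A]\le\int_{-\infty}^{-K}\lambda(u)\,\cE(u)^{4/5}\,\E^*\big[\cE(u')^{1/2}\big]\dd u ,
\end{align}
where the expectation is over $z$.

2. Since $0\le z\le|u|$, the bounds~\eqref{eq:lambda} and~\eqref{eq:decay} imply
\begin{align*}
\tfrac15\log\lambda(u)-\tfrac12\log\lambda(u')&\le C-\frac{\alpha|u|}{20}-\frac{\beta u^2}5+\frac{\beta(|u|-z)^2}8\\
&\le C-\frac{|u|}{20}\Big(\alpha+\frac32\beta|u|\Big)\le C-\frac{|u|}{20K_0}.
\end{align*}
Hence, the integrand in~\eqref{eq:far} is at most
\[
Ce^{-|u|/(20K_0)}\,(\lambda\cE)(u)^{4/5}\;\E^*\big[(\lambda\cE)(u')^{1/2}\big].
\]
By Jensen's inequality and the bound on the density of $z$, the expectation is at most $CM_0^{1/2}$. H\"older's inequality with exponents $5/4$ and $5$ now yields
\[
\Prob^*[\ell(X)<-K,\ Y\in A]\le Ce^{-K/(20K_0)}M_0^{4/5+1/2}.
\]
Since $M_0\le1$, we can fix an absolute constant $K$ such that this is at most $M_0/4$.

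3. By~\eqref{eq:dominate} and the independence of $X$ from $X_1,X_2,X_3$, an actual round rejects with probability at least
\[
(1-\tau)^3\,\Prob^*[\ell(X)<-K,\ Y\notin A,\ X_1,X_2,X_3\in\cG_+]\ge(1-\tau)^3\big((1-3\tau)M_K-M_0/4\big).
\]
By Assumption~\ref{ass}, this is at most $3\eps$. Thus, $\frac34M_K-\frac14M_0\le6\eps$. Finally, $\lambda\le C$ on $[-K,0]$, so Lemma~\ref{lem:layers} gives $M_K\ge M_0-C\eps$. The last two inequalities imply $M_0\le C\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}~(ii)]
The hypothesis is Assumption~\ref{ass}. Lemmas~\ref{lem:inside} and~\ref{lem:outside} give $\dist(A)\le\gamma(A\triangle H)\le C\eps p$.
\end{proof}

\subsection{Construction of the testers}\label{sec:reduction}
We finish with (P5). The simulation of samples by Gaussian queries follows the reduction between the two models in \cite{Chen25}. We adapt the accuracy to the measure of the set, so that no factor is lost.

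\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
1. For $0<\eps'\le1$, we define a procedure $\mathcal T(A,\eps')$. Draw two samples $X,X'$. Run Algorithm~\ref{algo} with accuracy $\eps'':=\min\{\eps_0,\eps'/\widehat C\}$, once for each of the vectors $\pm(X-X')$. A run is stopped, and counted as rejecting, if it needs more than $100\widehat C/\eps''$ calls. Accept if one of the two runs accepts.

This procedure always makes at most $C/\eps'$ calls. By Lemma~\ref{lem:direction}, Proposition~\ref{prop:core}~(i) and Markov's inequality, it accepts a half-space with $0<p\le3/4$ with probability at least $0.96$. By Proposition~\ref{prop:core}~(ii), it accepts a set with $\dist(A)>\eps'p$ with probability at most $0.1$.

2. The absolute tester first queries $\lceil5000/\eps\rceil$ independent Gaussian points. Let $B\in\{A,\R^n\setminus A\}$ be a set with empirical frequency $\widehat q\le1/2$, and put $q:=\gamma(B)$. Note that $\dist(B)=\dist(A)$, and that $B$ is a half-space if $A$ is. By Chebyshev's inequality, applied to both sets, the bound
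\[
|\widehat q-q|\le(q+\eps)/10
\]
holds with probability at least $0.99$. We assume this event. It implies $q\le3/4$.

If $\widehat q\le\eps/2$, the tester accepts. This is permitted, since then $\dist(A)\le q\le\eps$. Otherwise, we have $\widehat q/2\le q\le2\widehat q$, and the tester runs $\mathcal T(B,\eps')$ with $\eps':=\eps/(2\widehat q)$. Here, $\eps'\le1$ and $\eps'q\le\eps$. A sample of $B$ is simulated by querying Gaussian points until one lies in $B$, which takes $1/q\le2/\widehat q$ queries on average. Since $\mathcal T$ makes at most $C\widehat q/\eps$ calls, the expected number of queries is at most $C/\eps$. The tester stops and rejects when $100$ times this bound is reached. Its error probability is at most $0.06$ for half-spaces and at most $0.11$ for sets with $\dist(A)>\eps$.

3. The relative tester uses $O(1)$ Gaussian queries to estimate $p$ within $1/8$, with probability at least $0.99$. If the estimate is at most $5/8$, then $p\le3/4$, and the tester runs $\mathcal T(A,\eps)$. Otherwise $p\ge1/2$, and it runs the absolute $\eps/2$-tester. In both cases, the total error probability is less than $1/3$.
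\end{proof}

\section{Lower Bounds}\label{sec:lower}
We complete the proof of Theorem~\ref{thm:main} by the standard device of hiding a small modification in one of many places. A second example shows that the samples of the relative tester cannot be traded for queries. Both examples depend only on the first coordinate $x_1$, so they apply in every dimension. Let $\eps\le1/16$.

\subsection{A missing slab}
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $H_0:=\{x_1\ge0\}$ and let $\Phi$ be the standard normal distribution function. The set $\{5/8\le\Phi(x_1)\le7/8\}$ contains $M:=\lfloor1/(8\eps)\rfloor\ge1/(16\eps)$ disjoint slabs $S_1,\dots,S_M$ of measure $2\eps$, each given by an interval for $x_1$. Put $A_k:=H_0\setminus S_k$.

On every line parallel to the first axis, $A_k$ consists of two intervals, each of one-dimensional Gaussian measure at least $1/8\ge2\eps$. A half-space either misses one of these intervals or contains the gap between them. Hence, $\dist(A_k)\ge2\eps$, and testers of both kinds have to reject $A_k$.

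Run a tester with at most $N$ calls on $H_0$ and on $A_k$, with the same random choices. Generate the samples of $A_k$ from those of $H_0$ by discarding the points in $S_k$. The two runs agree unless a call of the first one involves a point of $S_k$. For some $k$, this has probability at most $N/M$. Since the acceptance probabilities differ by at least $1/3$, we get $N\ge M/3\ge1/(48\eps)$.
\end{proof}

\subsection{A rare half-space with an additional slab}
\begin{lemma}
If a relative $\eps$-tester always uses at most $N_s$ samples and at most $N_q<\infty$ queries, then $N_s\ge1/(6\eps)$.
\end{lemma}
\begin{proof}
For $t\ge1$, let $H_t:=\{x_1\ge t\}$ and $p_t:=\gamma(H_t)$. Choose $M:=\lfloor1/(8\eps p_t)\rfloor$ disjoint slabs $S_k\subset\{-1\le x_1\le0\}$ of measure $2\eps p_t$, and put $A_k:=H_t\cup S_k$. On a line parallel to the first axis, a half-space which meets $S_k$ contains either $\{x_1<-1\}$ or $\{0<x_1<1\}$. Both intervals are disjoint from $A_k$ and have measure at least $1/8$. Hence, $\dist(A_k)\ge2\eps p_t>\eps\gamma(A_k)$.

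Samples of $H_t$ and $A_k$ can be coupled such that they differ with probability at most $2\eps$. As above, some $S_k$ is queried in the run on $H_t$ with probability at most $N_q/M$. Thus, $1/3\le2\eps N_s+N_q/M$. The claim follows for $t\to\infty$.
\end{proof}

\section{Conclusion and Outlook}
We have determined the complexity of testing half-spaces under the Gaussian measure up to a constant factor. By Theorem~\ref{thm:main}, it is $\Theta(1/\eps)$ for the absolute and for the relative error. Thus, once samples are available, an event of arbitrarily small and unknown probability can be tested at the same cost as an event of probability $1/2$. The proof identifies an affine function in one window at low cost, and then transfers this information to all depths by hypercontractivity.

Our testers are adaptive and have two-sided error. We have not optimized the constants, which are very large. It would be interesting to know whether $O(1/\eps)$ calls also suffice without adaptivity or with one-sided error. The argument uses affine combinations and rotation invariance, and it does not apply to the discrete cube.

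\begin{thebibliography}{99}

\bibitem{Arora23}
V.~Arora, A.~Bhattacharyya, N.~Fleming, E.~Kelman, and Y.~Yoshida.
Low degree testing over the reals.
In \emph{Proceedings of SODA}, 2023.

\bibitem{Balcan12}
M.-F.~Balcan, E.~Blais, A.~Blum, and L.~Yang.
Active property testing.
In \emph{Proceedings of FOCS}, 2012.

\bibitem{Blum93}
M.~Blum, M.~Luby, and R.~Rubinfeld.
Self-testing/correcting with applications to numerical problems.
\emph{J. Comput. System Sci.}, 47:549--595, 1993.

\bibitem{Briet26}
J.~Bri\"et, D.~Castro-Silva, M.~Walter, and F.~Witteveen.
Testing bosonic and fermionic Gaussian states with a constant number of copies.
arXiv:2610.06794, 2026.

\bibitem{Carbery01}
A.~Carbery and J.~Wright.
Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$.
\emph{Math. Res. Lett.}, 8:233--248, 2001.

\bibitem{Carlen03}
E.~A.~Carlen, M.~C.~Carvalho, and M.~Loss.
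Determination of the spectral gap for Kac's master equation and related stochastic evolution.
\emph{Acta Math.}, 191:1--54, 2003.

\bibitem{Chen25}
X.~Chen, A.~De, Y.~Huang, Y.~Li, S.~Nadimpalli, R.~A.~Servedio, and T.~Yang.
Relative-error monotonicity testing.
In \emph{Proceedings of SODA}, 2025.

\bibitem{Chen26a}
X.~Chen, A.~De, Y.~Huang, S.~Nadimpalli, R.~A.~Servedio, and T.~Yang.
Halfspaces are hard to test with relative error.
In \emph{Proceedings of SODA}, 2026. arXiv:2511.06171.

\bibitem{Chen26b}
X.~Chen, A.~De, Y.~Huang, S.~Nadimpalli, R.~A.~Servedio, and T.~Yang.
Sublinear-query relative-error testing of halfspaces.
arXiv:2604.01557, 2026.

\bibitem{Chen26c}
X.~Chen, R.~Ferreira Pinto Jr., N.~Harms, and R.~A.~Servedio.
Distribution-robust halfspace testing.
arXiv:2611.27062, 2026.

\bibitem{ChenPatel22}
X.~Chen and S.~Patel.
Distribution-free testing for halfspaces (almost) requires PAC learning.
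In \emph{Proceedings of SODA}, 2022.

\bibitem{Fleming20}
N.~Fleming and Y.~Yoshida.
Distribution-free testing of linear functions on $\R^n$.
In \emph{Proceedings of ITCS}, 2020.

\bibitem{Goldreich17}
O.~Goldreich.
\emph{Introduction to Property Testing}.
Cambridge University Press, 2017.

\bibitem{Harms19}
N.~Harms.
Testing halfspaces over rotation-invariant distributions.
In \emph{Proceedings of SODA}, 2019.

\bibitem{Kagan73}
A.~M.~Kagan, Yu.~V.~Linnik, and C.~R.~Rao.
\emph{Characterization Problems in Mathematical Statistics}.
Wiley, 1973.

\bibitem{Matulef10}
K.~Matulef, R.~O'Donnell, R.~Rubinfeld, and R.~A.~Servedio.
Testing halfspaces.
\emph{SIAM J. Comput.}, 39:2004--2047, 2010.

\bibitem{Mossel15}
E.~Mossel and J.~Neeman.
Robust optimality of Gaussian noise stability.
\emph{J. Eur. Math. Soc.}, 17:433--482, 2015. arXiv:1210.4126.

\bibitem{ODonnell14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
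Cambridge University Press, 2014.

\bibitem{Schoenberg42}
I.~J.~Schoenberg.
Positive definite functions on spheres.
\emph{Duke Math. J.}, 9:96--108, 1942.

\bibitem{Yaghubi26}
M.~Yaghubi Rad, R.~Puig, S.~Hassanandani, L.~Coffman, J.~Eisert, C.~Bravo-Prieto, and A.~A.~Mele.
Testing quantum Gaussianity with constant sample complexity.
arXiv:2609.40270, 2026.

\end{thebibliography}

\end{document}
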